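\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RIT}{\mathrm{RIT}}
\newcommand{\coRP}{\mathrm{coRP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\PosSLP}{\mathrm{PosSLP}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Radical Identity Testing in Randomized Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f\in\Z[x_1,\ldots,x_k]$ be given by an arithmetic circuit, and let
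$a_i,d_i$ be positive integers written in binary. \emph{Radical identity
testing} ($\RIT$) asks whether $f$ vanishes at the real point
$(\sqrt[d_1]{a_1},\ldots,\sqrt[d_k]{a_k})$. Balaji, Nosan, Shirmohammadi and
Worrell placed this problem in $\coNP$ assuming the Generalized Riemann
Hypothesis. We prove
the following unconditionally.
\begin{itemize}
\item $\RIT$ is in $\coRP$. This matches the best known bound for
  polynomial identity testing, which reduces to it.

\item The same bound holds for circuits that also take real roots of odd
  index at internal gates, nested to any depth, and for identities between
  the real functions that such circuits compute. A single square root at an
  internal gate already makes the problem $\PosSLP$-hard.

\item Given positive integers $b_1,\ldots,b_k$ and an odd $D$, we can sample
  in randomized polynomial time a prime $p\equiv 3\pmod 4$ such that every
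  $b_j$ is a square modulo $p$ and $\gcd(p-1,D)=1$. The algorithm works
  whether or not Siegel zeros exist.
\end{itemize}
\end{abstract}

\section{Introduction}\label{intro}

Let $a_1,\ldots,a_k$ and $d_1,\ldots,d_k$ be positive integers in binary, and
let $\sqrt[d_i]{a_i}$ denote the positive real root. Given these integers and
an arithmetic circuit for $f\in\Z[x_1,\ldots,x_k]$, the \emph{Radical
Identity Testing problem} ($\RIT$) is to decide whether
$f(\sqrt[d_1]{a_1},\ldots,\sqrt[d_k]{a_k})=0$. Both $f$ and the number field
generated by the radicals can have exponential degree, and a nonzero value can
be doubly exponentially small. So direct symbolic computation and numerical
approximation both take exponential time.

The algebraic structure of the problem comes from a classical theorem of
Besicovitch~\cite{Bes40}.

\begin{theorem}\label{besicovitch}
If $a_1,\ldots,a_k$ are distinct primes, then the numbers
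$\prod_i a_i^{e_i/d_i}$ with $0\le e_i<d_i$ are linearly independent over
$\Q$.
\end{theorem}

In this case $\RIT$ asks exactly whether $f$ belongs to
$\ideal{x_1^{d_1}-a_1,\ldots,x_k^{d_k}-a_k}$. This is a \emph{univariate
ideal}: each generator involves one variable. Arvind, Chatterjee, Datta and
Mukhopadhyay~\cite{ACDM18} cast several algorithmic problems as membership in
such ideals, and decide membership by \emph{evaluating} the exponentially long
remainder without writing it down. They dispose of the generators in turn, and
replace a variable by a scalar once its generator has been used. When the
generators have distinct roots, they evaluate at a common zero, following
Alon's Nullstellensatz~\cite{Alo99}, and represent that zero by a stand-in with
polynomially many bits. Our algorithm also evaluates at a stand-in for a common zero. Their stand-in is a complex
approximation and their running times are polynomial in the degrees, so a
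different stand-in is needed here.

Several special cases of $\RIT$ have efficient algorithms. Without radicals it
is the zero test for integer circuits, which Sch\"onhage~\cite{Sch79} solved by
computing with a random modulus. Bl\"omer~\cite{Blo91} handled sums of
radicals. Chen and Kao~\cite{CK00} and Bl\"omer~\cite{Blo98} evaluate
numerically at a random conjugate of the given point. Their running time is
polynomial in the logarithm of a bound on the conjugates of the value, and for
circuits this logarithm is exponential.

The general problem was studied by Balaji, Nosan, Shirmohammadi and
Worrell~\cite{BNSW22}. They reduce the circuit modulo a prime that splits
completely in the normal closure of the field of radicals. Under the
Generalized Riemann Hypothesis (GRH) there is a suitable prime of polynomial
length, which puts $\RIT$ in $\coNP$. Such primes have exponentially small
density, so the algorithm has to guess one. For square roots of primes they
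find the split primes by quadratic reciprocity, and obtain $\coRP$ under GRH
and $\coNP$ unconditionally. This left open whether $\RIT$ has an efficient
randomized algorithm, even under GRH. To our knowledge, the only published
unconditional bounds come from the existential theory of the reals, which is in
PSPACE and, by a recent preprint, in the counting hierarchy~\cite{Mei26}.

\subsection{Our Results}

Our first result answers this question and needs no hypothesis. Here
membership in $\coRP$ means that a zero value is always reported as zero, and
a nonzero value is detected with probability at least $1/2$.

\begin{theorem}\label{thm-rit}
$\RIT$ is in $\coRP$.
\end{theorem}

Polynomial identity testing over $\Z$ reduces to the case without
radicals~\cite{ABKM09}. Hence a deterministic polynomial-time algorithm would
imply circuit lower bounds~\cite{KI04}. We prove Theorem~\ref{thm-rit} for a
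larger class of expressions, in which roots may be nested.

\begin{definition}\label{def-circuit}
A \emph{radical circuit} has input gates labelled by integers or by positive
real radicals $\sqrt[d]{a}$, where $a,d\ge1$ are arbitrary integers. Its
internal gates are $+$ and $\times$ gates of fan-in two, and \emph{root gates}.
A root gate has an odd index $d$ and returns the real $d$-th root of its
argument. All integers are in binary, and the \emph{size} of the circuit is the
length of its description.
\end{definition}

\begin{theorem}\label{thm-nested}
Deciding whether a radical circuit evaluates to zero is in $\coRP$.
\end{theorem}

Division by nonzero values can also be allowed, by carrying a numerator and a
denominator at each gate. The standard approaches to nested radicals,
separation bounds~\cite{BFMSS09} and denesting~\cite{Lan92}, take time
exponential in the number of roots.

The idea of the proof is to use a prime field in which roots behave as they do
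in $\R$. If $\gcd(d,p-1)=1$, every element of $\F_p$ has exactly one $d$-th
root. If $p\equiv3\pmod4$, every nonzero square has exactly one square root
that is again a square, so the squares play the part of the positive numbers.
In such a field we can solve the generators one at a time, each by modular
exponentiation. For example, $\sqrt[3]{2+\sqrt5}+\sqrt[3]{2-\sqrt5}=1$. In
$\F_{11}$ we take $\sqrt5=4$, and the left side becomes
$\sqrt[3]{6}+\sqrt[3]{9}=8+4=1$.

This choice of primes is the opposite of the one in~\cite{BNSW22}, where $\F_p$
contains all the relevant roots of unity. It is also what makes nesting
possible. A nested root may already lie in the field generated by the earlier
gates, as both cube roots in the example do. Then only one of its branches is
consistent with the earlier choices. Since $\F_p$ offers only one branch, we
never have to find out when this happens. Modular evaluation of expressions
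that are not polynomials goes back at least to Gonnet~\cite{Gon84}.

A radical circuit that also has variable inputs $x_1,\ldots,x_n$ computes a
continuous function on $\R^n$. Polynomial identity testing extends to these
functions.

\begin{theorem}\label{thm-functions}
Deciding whether a radical circuit with variables computes the zero function on
$\R^n$ is in $\coRP$.
\end{theorem}

\begin{remark}
There is a reason for requiring odd indices at internal gates. The problem
$\PosSLP$ asks whether an integer $w$ given by a circuit is positive. The sum
of square roots problem reduces to it~\cite{ABKM09}, and no efficient
randomized algorithm for it is known. Since $w>0$ if and only if
$\sqrt{(2w-1)^2}-(2w-1)=0$, one internal square root makes zero testing
$\PosSLP$-hard.
\end{remark}

It remains to find the primes. Let $b_1,\ldots,b_k,D$ be positive integers with
$D$ odd. We call a prime $p$ \emph{admissible} for $(b_1,\ldots,b_k;D)$ if
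\[
p\equiv3\pmod4,\qquad \gcd\big(p(p-1),D\big)=1,\qquad
\leg{b_j}{p}=1\quad(1\le j\le k).
\]

\begin{theorem}\label{thm-primes}
There is a randomized polynomial-time algorithm that takes
$b_1,\ldots,b_k,D$ in binary and $t$ in unary, and either outputs an admissible
prime or reports failure. For every fixed set $B$ of at most $2^t$ primes, it
outputs an admissible prime outside $B$ with probability at least $3/4$.
\end{theorem}

Every prime $p\equiv-1\pmod{8Db_1\cdots b_k}$ is admissible. Under GRH it is
therefore enough to sample from one arithmetic progression, as is done for
square roots in~\cite{BNSW22}. Without GRH, a Siegel zero could make admissible
primes very rare. We show that in that event the algorithm can identify the
responsible quadratic character, and then find primes among the values of the
associated quadratic form. The principle that a Siegel zero lets a sieve detect
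primes is known from the work of Heath-Brown~\cite{HB83}. Granville and
Mollin~\cite{GM00} applied it to quadratic polynomials.

\subsubsection*{Organization}
Section~\ref{prelim} collects the background. Section~\ref{sec-zero} derives
Theorems~\ref{thm-rit}, \ref{thm-nested} and~\ref{thm-functions} from
Theorem~\ref{thm-primes}, which is proved in Section~\ref{sec-primes}. The
proofs of three lemmas are in the appendix.

\section{Preliminaries}\label{prelim}

Throughout, $p$ and $\ell$ denote primes, $\leg{\cdot}{m}$ is the Jacobi
symbol, and $\varphi$ is Euler's function.

\subsubsection*{Univariate Ideals of Real Radicals}

We cannot factor the radicands, but the following substitute is enough.

\begin{fact}[See \cite{BDS93}]\label{refine}
Given a list of positive integers, one can compute in polynomial time pairwise
coprime integers greater than $1$, none of them a perfect square and each
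dividing a member of the list, and write every member of the list as a product
of their powers.
\end{fact}

Factor refinement gives the coprime integers, and any perfect square among them
is repeatedly replaced by its square root. The next lemma is the form of
Theorem~\ref{besicovitch} that we need. It is a special case of a theorem of
Mordell~\cite{Mor53}, and Appendix~\ref{app-algebra} recalls the short proof.

\begin{lemma}\label{maximal}
Let $b_1,\ldots,b_k$ be pairwise coprime positive integers that are not perfect
squares, let $N$ be a power of $2$, and let $\rho_j=\sqrt[N]{b_j}$. A polynomial
in $\Q[y_1,\ldots,y_k]$ vanishes at $(\rho_1,\ldots,\rho_k)$ if and only if it
lies in $I=\ideal{y_1^N-b_1,\ldots,y_k^N-b_k}$.
\end{lemma}

Thus $\Q(\rho_1,\ldots,\rho_k)\cong\Q[y_1,\ldots,y_k]/I$. Any common zero of
the generators of $I$ in a field $\Omega\supseteq\Q$ therefore defines an
embedding of $\Q(\rho_1,\ldots,\rho_k)$ in $\Omega$.

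\subsubsection*{On Roots of Binomials}

\begin{fact}[See \cite{Lang02}, Chapter VI, Theorem 9.1]\label{abel}
Let $K$ be a field, $\alpha\in K$, and $\ell$ an odd prime. Then
$x^\ell-\alpha$ is either irreducible over $K$ or has a root in $K$.
\end{fact}

The next field is used only in the analysis. It is constructed in
Appendix~\ref{app-algebra}.

\begin{lemma}\label{omega}
Suppose $\gcd(p(p-1),D)=1$. There is an algebraic extension $\Omega_p$ of the
$p$-adic field $\Q_p$ whose residue field is $\F_p$, and in which every element
has an $\ell$-th root for every prime $\ell\mid D$.
\end{lemma}

\subsubsection*{Primes in Progressions and the Sieve}

Let $\theta(x;Q,r)$ be the sum of $\ln p$ over the primes $p\le x$ with
$p\equiv r\pmod Q$. We use the following unconditional form of Linnik's
theorem. It follows from the asymptotic formula of Thorner and Zaman on taking
$A$ so large that the relative error is at most $1/2$.

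\begin{theorem}[See \cite{TZ24}, Corollary 1.4]\label{linnik}
There is an absolute integer constant $A\ge1$ such that for all $Q\ge3$, all
$r$ coprime to $Q$ and all $x\ge Q^A$,
\[
\frac12\cdot\frac{\lambda(x,r)\,x}{\varphi(Q)}\ \le\ \theta(x;Q,r)\ \le\
\frac32\cdot\frac{\lambda(x,r)\,x}{\varphi(Q)}.
\]
Here, for each $Q$, either $\lambda$ is identically $1$, or
$\lambda(x,r)=1-\chi(r)x^{\beta-1}/\beta$ for a nonprincipal real character
$\chi$ modulo $Q$ and a number $\beta\in(1/2,1)$, both depending only on $Q$.
\end{theorem}

In the second case $\chi$ is called the \emph{exceptional character}, and
$\beta$ is its Siegel zero. We also use the fundamental lemma of the sieve in
dimension two. By Mertens' theorem, the bound on $g$ below gives the dimension
condition with an absolute constant.

\begin{theorem}[See \cite{FI10}, Lemma 6.8]\label{sieve}
There is an absolute integer constant $\kappa\ge1$ with the following property.
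Let $W$ be a random positive integer, let $z\ge2$, and let $g$ be a
multiplicative function with $0\le g(\ell)\le1-(1-1/\ell)^2$ for all primes
$\ell$. Then $W$ has no prime factor below $z$ with probability at least
\[
\frac12\prod_{\ell<z}\big(1-g(\ell)\big)\ -
\sum_{\substack{m\le z^\kappa\\ m\text{ squarefree}}}
\big|\Pr[m\text{ divides }W]-g(m)\big|.
\]
\end{theorem}

\section{Zero Testing for Radical Circuits}\label{sec-zero}

In this section we prove Theorems~\ref{thm-rit}, \ref{thm-nested}
and~\ref{thm-functions}. We first arrange that all roots of even index come
from one univariate ideal.

\begin{definition}
A radical circuit is in \emph{normal form} if its radical inputs are
$\rho_j=\sqrt[N]{b_j}$, $1\le j\le k$, with $N$ and $b_1,\ldots,b_k$ as in
Lemma~\ref{maximal}.
\end{definition}

\begin{lemma}\label{normal}
A radical circuit can be put in normal form in polynomial time without changing
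its value.
\end{lemma}

\begin{proof}
Let the radical inputs be $\sqrt[d_i]{a_i}$. By Fact~\ref{refine}, write
$a_i=\prod_jb_j^{n_{ij}}$. Write $d_i=2^{e_i}d_i'$ with $d_i'$ odd, and put
$e=\max_ie_i$ and $N=2^e$. Then $\sqrt[d_i]{a_i}$ is the real $d_i'$-th root of
$\prod_j\rho_j^{\,n_{ij}2^{e-e_i}}$. We compute this product by repeated
squaring and apply one root gate.
\end{proof}

Let $C$ be a circuit of size $s$ in normal form, with $N=2^e$, and let $D$ be
the product of the indices of its root gates. Then $C$ has at most $s$ gates,
$k\le s$, and $N$, $D$, the $b_j$ and the integer inputs are at most $2^s$ in
absolute value. Let $K\subseteq\R$ be the field generated by the values of all
gates. We have
\begin{equation}\label{degree}
[K:\Q]\le N^kD\le2^{s^2+s}.
\end{equation}

For a prime $p$ admissible for $(b_1,\ldots,b_k;D)$, define $C_p\in\F_p$ by
evaluating the gates of $C$ in topological order as follows.
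\begin{itemize}
\item Integer inputs, sums and products are computed modulo $p$.
\item The input $\rho_j$ gets the value $c_j$ obtained from $b_j$ by applying
  the map $x\mapsto x^{(p+1)/4}$ exactly $e$ times. This map sends a nonzero
  square to one of its square roots, which is again a square. Hence
  $c_j^N=b_j$.
\item A root gate of index $d$ applies $x\mapsto x^{\bar d}$, where
  $\bar d\ge1$ and $d\bar d\equiv1\pmod{p-1}$. This gives the unique $d$-th
  root in $\F_p$.
\end{itemize}
The computation takes time $\mathrm{poly}(s,\log p)$. To show that it respects
every relation among the real gate values, we extend an embedding through the
root gates one at a time.

\begin{lemma}\label{extend}
Let $d$ be odd, and let $\Omega$ be a field in which every element has an
$\ell$-th root for every prime $\ell\mid d$. Let $E$ be a subfield of $\R$ and
let $\alpha\in E$. Then every embedding $\sigma:E\to\Omega$ extends to
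$E(\sqrt[d]{\alpha})$, where $\sqrt[d]{\alpha}$ is the real root.
\end{lemma}

\begin{proof}
A real $d$-th root is a composition of real roots of odd prime index, so we may
assume that $d=\ell$ is prime. If $x^\ell-\alpha$ is irreducible over $E$,
extend $\sigma$ by sending $\sqrt[\ell]{\alpha}$ to an $\ell$-th root of
$\sigma(\alpha)$. Otherwise $x^\ell-\alpha$ has a root in $E$, by
Fact~\ref{abel}. That root is real, so it equals $\sqrt[\ell]{\alpha}$, and
there is nothing to extend.
\end{proof}

\begin{lemma}\label{main-lemma}
Let $\alpha\in\R$ be the value of $C$.
\begin{enumerate}
\item If $\alpha=0$, then $C_p=0$ for every admissible prime $p$.
\item If $\alpha\ne0$, then $C_p=0$ for at most $2^{4s^2}$ admissible primes
  $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an admissible $p$, and take $\Omega_p$ from Lemma~\ref{omega}. Since
$p\nmid 2b_j$, Hensel's lemma lifts $c_j$ to a root $\hat c_j\in\Z_p$ of
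$y^N-b_j$. By Lemma~\ref{maximal} there is an embedding
$\Q(\rho_1,\ldots,\rho_k)\to\Omega_p$ with $\rho_j\mapsto\hat c_j$. Applying
Lemma~\ref{extend} at each root gate in turn, we extend it to
$\sigma:K\to\Omega_p$.

The value $\gamma$ of any gate is an algebraic integer. So $\sigma(\gamma)$
lies in the valuation ring of $\Omega_p$ and has a residue
$\overline\gamma\in\F_p$.

\begin{claim}
For every gate, $\overline\gamma$ is the value given to that gate in the
computation of $C_p$.
\end{claim}

\begin{proof}[Proof of Claim]
This holds at the inputs by construction. It is preserved at sums and products
because $\gamma\mapsto\overline\gamma$ is a ring homomorphism on the algebraic
integers of $K$. If a root gate of index $d$ has argument $\delta$ and value
$\gamma$, then $\gamma^d=\delta$, and so
$\overline\gamma^{\,d}=\overline\delta$. This equation has only one solution
$\overline\gamma$ in $\F_p$, which is the one computed.
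\end{proof}

Hence $C_p=\overline\alpha$, which proves the first part. Now let $\alpha\ne0$,
and let $P\in\Z[y]$ be its monic minimal polynomial. Then $P(0)\ne0$. As
$P(\overline\alpha)=0$ in $\F_p$, the equality $C_p=0$ forces $p\mid P(0)$.

It remains to bound $P(0)$. Under any embedding $K\to\C$, the value of the
$j$-th gate has modulus at most $2^{s2^j}$. Indeed, the inputs have modulus at
most $2^s$, and a gate whose arguments have modulus at most $M\ge2$ has modulus
at most $M^2$. With~\eqref{degree} this gives
\[
\log_2|P(0)|\le s2^s\cdot2^{s^2+s}\le2^{4s^2},
\]
which bounds the number of prime divisors of $P(0)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-rit} and~\ref{thm-nested}}

An instance of $\RIT$ is a radical circuit without root gates, so it suffices
to prove Theorem~\ref{thm-nested}. Use Lemma~\ref{normal} to obtain a circuit
$C$ in normal form, of size $s$. Run the algorithm of
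Theorem~\ref{thm-primes} on $(b_1,\ldots,b_k;D)$ with $t=4s^2$. If it returns a
prime $p$ and $C_p\ne0$, answer ``nonzero''. Otherwise answer ``zero''.

\subsubsection*{Correctness of the algorithm}
Any prime returned is admissible. By the first part of
Lemma~\ref{main-lemma}, a zero value is always reported as zero. If the value
is nonzero, let $B$ be the set of admissible primes with $C_p=0$. It depends
only on $C$, and $|B|\le2^t$ by the second part. So the answer is ``nonzero''
with probability at least $3/4$.

\subsubsection*{Time complexity}
The size $s$ is polynomial in the input length. Sampling $p$ takes time
$\mathrm{poly}(s)$, so $p$ has $\mathrm{poly}(s)$ bits and $C_p$ is computed in
polynomial time. \qed

\subsection{Identity Testing for Radical Functions}

We reduce Theorem~\ref{thm-functions} to Theorem~\ref{thm-nested} by a random
substitution. The following lemma shows that this is safe.

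\begin{lemma}\label{zeroset}
Let a radical circuit of size $s$ in normal form compute $f:\R^n\to\R$. If $f$
is not the zero function, then its zeros are contained in the zero set of a
nonzero polynomial of degree at most $2^{3s^2}$.
\end{lemma}

\begin{proof}
Call a point of $\R^n$ \emph{generic} if its coordinates are algebraically
independent over $\Q$. Fix a generic $\vec\xi$, and let $K$ be the field
generated by $\vec\xi$ and the gate values at $\vec\xi$. As in~\eqref{degree},
$[K:\Q(\vec\xi)]\le2^{s^2+s}$. The number $f(\vec\xi)$ is integral over the
integrally closed ring $\Z[\vec\xi]$. So its minimal polynomial over
$\Q(\vec\xi)$ is $P(\vec\xi,y)$ for some $P\in\Z[\vec x,y]$ that is monic in
$y$.

Let $\vec\eta$ be any generic point. There is an embedding
$\Q(\rho_1,\ldots,\rho_k,\vec\xi)\to\R$ that fixes the $\rho_j$ and sends
$\vec\xi$ to $\vec\eta$. By Lemma~\ref{extend} with $\Omega=\R$, it extends to
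$K$. Since real roots of odd index are unique, the extension sends each gate
value at $\vec\xi$ to the value of the same gate at $\vec\eta$. Hence
$P(\vec\eta,f(\vec\eta))=0$. Generic points are dense and $f$ is continuous, so
$P(\vec x,f(\vec x))=0$ on all of $\R^n$.

If $f(\vec\xi)=0$, then $P=y$ and $f$ is the zero function. Therefore
$f(\vec\xi)\ne0$, and $P_0=P(\vec x,0)$ is a nonzero polynomial that vanishes
wherever $f$ does.

To bound its degree, extend the non-archimedean absolute value
$|g/h|=2^{\deg g-\deg h}$ from $\Q(\vec\xi)$ to its algebraic closure. By
induction, all conjugates of the value of the $j$-th gate have absolute value
at most $2^{2^j}$. Thus $\deg P_0\le2^s\cdot2^{s^2+s}\le2^{3s^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-functions}]
Put the circuit in normal form, substitute independent uniform integers from
$[1,2^{3s^2+3}]$ for the variables, and run the algorithm of
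Theorem~\ref{thm-nested}. The zero function is always reported as zero. For any
other function, Lemma~\ref{zeroset} and the Schwartz--Zippel
lemma~\cite{Sch80,Zip79} show that the substituted circuit is nonzero with
probability at least $7/8$. So we detect it with probability at least
$\frac78\cdot\frac34>\frac12$.
\end{proof}

\section{Sampling Admissible Primes}\label{sec-primes}

In this section we prove Theorem~\ref{thm-primes}. Now $n$ denotes the input
length, increased if necessary so that it exceeds a suitable absolute constant.
In particular $t\le n$ and $Db_1\cdots b_k\le2^n$. All implied constants are
absolute, and $o(1)$ refers to $n\to\infty$.

\subsection{The Residue Classes}

By trial division, remove from $D,b_1,\ldots,b_k$ all prime factors up to $8n$.
Call the odd primes found in this way \emph{small moduli}. Apply
Fact~\ref{refine} to the remaining cofactors, and call the resulting integers
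\emph{large moduli}. List all the moduli as $m_3,\ldots,m_h$, where
$2\le h\le n+2$. They are odd, pairwise coprime and not perfect squares. Each
of $D,b_1,\ldots,b_k$ is a product of powers of $2$ and of the $m_i$. Put
\[
Q=8m_3\cdots m_h\le2^{n+3}.
\]
Define integers $\Delta_i$ and real characters $\psi_i$ modulo $Q$ by
\begin{align*}
\Delta_1&=-1, & \psi_1(u)&=(-1)^{(u-1)/2},\\
\Delta_2&=2, & \psi_2(u)&=(-1)^{(u^2-1)/8},\\
\Delta_i&=(-1)^{(m_i-1)/2}m_i, & \psi_i(u)&=\leg{u}{m_i}\qquad(3\le i\le h).
\end{align*}
By quadratic reciprocity, for all $i$ and all primes $\ell\nmid Q$,
\begin{equation}\label{reciprocity}
\psi_i(\ell)=\leg{\Delta_i}{\ell}
\qquad\text{and}\qquad
\psi_i(-1)=\operatorname{sign}\Delta_i.
\end{equation}
Let $H$ be the group of units $u$ modulo $Q$ such that $\psi_i(u)=1$ for all
$i$, and $u\equiv1\pmod{m_i}$ for every small $m_i$.

\begin{lemma}\label{classes}
The group $H$ has the following properties.
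\begin{enumerate}
\item For at least $3/4$ of the $u\in H$, every prime $p\equiv-u\pmod Q$ is
  admissible. The element $u=1$ is one of these.
\item Every real character modulo $Q$ that is trivial on $H$ equals
  $\prod_{i\in S}\psi_i$ for some $S\subseteq\{1,\ldots,h\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\equiv-u\pmod Q$ with $u\in H$. Then $p\nmid Q$, so $p\nmid D$.
By~\eqref{reciprocity},
$\leg{\Delta_i}{p}=\psi_i(-u)=\operatorname{sign}\Delta_i$. For $i=1$ this says
$p\equiv3\pmod4$. It follows that $\leg{|\Delta_i|}{p}=1$ for all $i$, and so
$\leg{b_j}{p}=1$ for all $j$.

Thus $p$ is admissible unless $u\equiv-1\pmod\ell$ for some prime $\ell\mid D$.
Since $\ell$ is odd, this does not happen when $u=1$ or when $\ell$ is a small
modulus. Any other $\ell\mid D$ exceeds $8n$ and divides a large $m_i$. A
uniform $u\in H$ is uniform modulo $m_i$ on a subgroup of index two of the
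units, so
\[
\Pr[u\equiv-1\ (\mathrm{mod}\ \ell)]\le\frac2{\ell-1}\le\frac1{4n}.
\]
At most $n$ primes divide $D$, and the first part follows.

By the Chinese remainder theorem, $(\Z/Q)^\times/H$ is the product of
$(\Z/8)^\times$, a cyclic group $(\Z/m_i)^\times$ for each small $m_i$, and a
group of order two for each large $m_i$. The real characters of the first
factor are generated by $\psi_1$ and $\psi_2$. Each other factor has the
corresponding $\psi_i$ as its only nontrivial real character.
\end{proof}

The second part explains why we use $H$ and not just the class of $-1$. An
exceptional character that is constant on $-H$ can be written down without
factoring $Q$.

With $A$ and $\kappa$ from Theorems~\ref{linnik} and~\ref{sieve}, set
\[
z=2^{A(n+3)},\qquad Y=z^{2\kappa+1},\qquad X=QY^2,\qquad L=\ln X,\qquad
\tau=L^{-5}.
\]
Then $z\ge Q^A$, $Y\ge z^3$ and $n+2\le L=O(n)$. To \emph{draw from the class
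$r$} means to choose uniformly one of the $Y^2$ integers in $[1,X]$ that are
congruent to $r$ modulo $Q$.

\begin{lemma}\label{draw}
If $r$ is coprime to $Q$, a draw from the class $r$ is prime with probability
between $\lambda(X,r)/(2L)$ and $2L\,\lambda(X,r)$.
\end{lemma}

\begin{proof}
Each prime $p\le X$ in the class is odd, so $1\le\ln p\le L$. The number of
these primes is therefore between $\theta(X;Q,r)/L$ and $\theta(X;Q,r)$. As $Q$
has at most $n+1$ distinct prime factors,
$1\le Q/\varphi(Q)\le\prod_{j=1}^{n+1}(1+1/j)=n+2\le L$. Now apply
Theorem~\ref{linnik}.
\end{proof}

\subsection{Primes from an Exceptional Character}

We call the input \emph{obstructed} if there is an exceptional character $\chi$
modulo $Q$ such that
\begin{equation}\label{obstructed}
\chi(-u)=1\ \text{ for all }u\in H,
\qquad\text{and}\qquad 1-X^{\beta-1}/\beta<\tau.
\end{equation}
In this case $\chi(-1)=1$ and $\chi$ is trivial on $H$. By
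Lemma~\ref{classes}, $\chi=\prod_{i\in S}\psi_i$ for a nonempty set $S$. Put
$\Delta=\prod_{i\in S}\Delta_i$. By~\eqref{reciprocity}, $\Delta>0$ and
$\chi(\ell)=\leg{\Delta}{\ell}$ for all primes $\ell\nmid Q$. In particular
$S\ne\{1\}$, so $\Delta$ is a nonempty product of pairwise coprime nonsquares
dividing $Q$. Hence $\Delta$ is not a square, it divides $Q$, and
$\Delta\ge2$.

Consider the polynomial
\[
F_\Delta(v,w)=\Delta(Qw)^2-(1+Qv)^2
\]
on the integer box $0\le v<Y$, $Y\le w<2Y$. Its values there lie between
$Q^2Y^2$ and $4Q^3Y^2$, and they are all congruent to $-1$ modulo $Q$. So every
prime value is admissible.

\begin{lemma}\label{form}
If the input is obstructed, then for a uniform point $(v,w)$ of the box,
$F_\Delta(v,w)$ is prime with probability $\Omega(L^{-2})$.
\end{lemma}

The reason is that a prime $\ell$ divides a noticeable fraction of the values
only if $\chi(\ell)=1$, and~\eqref{obstructed} makes the large primes of this
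kind sparse. Hence a value without small prime factors is usually prime. The
full proof is in Appendix~\ref{app-sieve}.

\subsection{Proof of Theorem~\ref{thm-primes}}

The algorithm produces a list of candidates in three steps.
\begin{enumerate}
\item Repeat $\lceil L^7\rceil$ times: choose a uniform $u\in H$, draw from the
  class $-u$, and add the result to the list.
\item For each $1\le i\le h$, find a unit $u_i$ modulo $Q$ with
  $\psi_i(u_i)=-1$ and $\psi_j(u_i)=1$ for $j\ne i$. Draw $\lceil L^2\rceil$
  times from the class $u_i$. Let $S'$ be the set of $i$ for which some draw is
  prime, and put $\Delta'=\prod_{i\in S'}\Delta_i$.
\item If $\Delta'\ge2$, repeat $\lceil L^3\rceil$ times: choose a uniform point
  $(v,w)$ of the box, and add $F_{\Delta'}(v,w)$ to the list.
\end{enumerate}
It outputs the first candidate that is an admissible prime, and reports failure
if there is none.

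\subsubsection*{Correctness of the algorithm}

\begin{claim}
With probability $1-o(1)$, some candidate is an admissible prime.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose first that the input is not obstructed. Then $\lambda(X,-u)\ge\tau$ for
at least half of the $u\in H$. This is clear if there is no exceptional
character, or if $1-X^{\beta-1}/\beta\ge\tau$. Otherwise $\chi$ takes the value
$-1$ somewhere on the coset $-H$, hence on at least half of it, and
$\lambda\ge1$ there. By Lemmas~\ref{classes} and~\ref{draw}, each round of
Step~1 gives an admissible prime with probability at least
$\frac14\cdot\frac{\tau}{2L}=\frac18L^{-6}$. All rounds fail with probability at
most $e^{-L/8}$.

Now suppose that the input is obstructed. We have $\chi(u_i)=-1$ exactly when
$i\in S$. If $i\in S$, then $\lambda(X,u_i)\ge1$, and Lemma~\ref{draw} gives
$\Pr[i\notin S']\le e^{-L/2}$. If $i\notin S$, then $\lambda(X,u_i)<\tau$, and
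\[
\Pr[i\in S']\le\lceil L^2\rceil\cdot2L\tau=O(L^{-2}).
\]
Since $h\le L$, we have $S'=S$, and so $\Delta'=\Delta$, with probability
$1-O(1/L)$. Given this, Lemma~\ref{form} shows that Step~3 finds an admissible
prime with probability $1-e^{-\Omega(L)}$.
\end{proof}

A candidate from Step~1 equals any fixed integer with probability at most
$Y^{-2}$. For a candidate from Step~3 this probability is at most $1/Y$,
because $F_{\Delta'}(v,w)$ is injective in $v\ge0$ for fixed $\Delta'$ and $w$.
There are $O(n^7)$ candidates, $|B|\le2^n$, and $Y\ge2^{3n}$. So with
probability $1-o(1)$ no candidate lies in $B$.

\subsubsection*{Time complexity}

All the integers involved have $O(n)$ bits. Admissibility is checked
deterministically in polynomial time, using~\cite{AKS04} for primality.

Uniform elements of $H$ and the units $u_i$ are assembled from their residues
modulo $8$ and modulo the $m_i$. This only requires random units modulo $m_i$
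with a prescribed Jacobi symbol. Such units make up at least $1/3$ of the
residues for a small $m_i$, and at least $\frac12(1-\frac{n}{8n})=\frac7{16}$
for a large $m_i$. Thus every random choice can be made by rejection sampling
with constant success probability. We report failure if any such choice takes
more than $n$ attempts, which has probability $o(1)$.

The algorithm therefore runs in polynomial time, and it outputs an admissible
prime outside $B$ with probability $1-o(1)\ge3/4$. \qed

\appendix

\section{Proofs in Section~\ref{prelim}}\label{app-algebra}

\subsection{Proof of Lemma~\ref{maximal}}

Every element of $I$ vanishes at $(\rho_1,\ldots,\rho_k)$. The remainder of a
polynomial modulo $I$ has degree less than $N$ in each variable. So it suffices
to show that the numbers $\prod_j\rho_j^{e_j}$ with $0\le e_j<N$ are linearly
independent over $\Q$.

Let $\gamma$ be the ratio of two of them with different exponent vectors. Then
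$\gamma^N=\prod_jb_j^{n_j}$, where some $n_j$ is not divisible by $N$. Some
prime occurs to an odd power in that $b_j$, and it divides no other $b_i$. As
$N$ is a power of $2$, the exponent of this prime in $\gamma^N$ is not divisible
by $N$. Hence $\gamma$ is irrational.

Let $m\ge2$ be least with $\gamma^m\in\Q$. All complex roots of $x^m-\gamma^m$
have modulus $\gamma$, so a monic rational factor of degree $m'\ge1$ has
constant term $\pm\gamma^{m'}$. This forces $m'=m$. So $x^m-\gamma^m$ is the
minimal polynomial of $\gamma$, and the trace of $\gamma$ from
$\Q(\rho_1,\ldots,\rho_k)$ to $\Q$ is zero.

Given a rational linear relation among the products, divide it by any one of
the products and take the trace. This shows that the coefficient of that
product is zero. \qed

\subsection{Proof of Lemma~\ref{omega}}

In an algebraic closure of $\Q_p$, put $\pi_0=p$ and choose $\pi_{j+1}$ with
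$\pi_{j+1}^D=\pi_j$. Let $E_j=\Q_p(\pi_j)$. The polynomial $x^{D^j}-p$ is
Eisenstein, so $E_j$ is totally ramified over $\Q_p$, with uniformizer $\pi_j$
and residue field $\F_p$. The increasing union $\Omega_p=\bigcup_jE_j$ also has
residue field $\F_p$.

Let $\ell\mid D$. A nonzero element of $E_j$ has the form $\pi_j^mu$, with
$m\in\Z$ and $u$ a unit. The element $\pi_j$ has the $\ell$-th root
$\pi_{j+1}^{D/\ell}$. Since $\ell\nmid p-1$, the residue of $u$ has an $\ell$-th
root in $\F_p$. Since $\ell\ne p$, Hensel's lemma lifts it to an $\ell$-th root
of $u$ in $E_j$. \qed

\section{Proof of Lemma~\ref{form}}\label{app-sieve}

Let $W=F_\Delta(v,w)$ for a uniform point of the box, and put $R=2Q^{3/2}Y$.
Then $1<W\le R^2$, so $W$ is prime if it has no prime factor up to $R$. Since
$Q\ge8$ and $Y\ge Q^3$, every prime $\ell\le R$ satisfies
\begin{equation}\label{range}
\Delta\ell\le2Q^{5/2}Y\le Y^2\le X.
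\end{equation}

No prime $\ell\mid Q$ divides $W$, as $W\equiv-1\pmod Q$. For $\ell\nmid Q$ there
are two cases.
\begin{itemize}
\item If $\chi(\ell)=-1$, then $\ell\mid W$ if and only if
  $w\equiv1+Qv\equiv0\pmod\ell$.
\item If $\chi(\ell)=1$, choose $c$ with $c^2\equiv\Delta\pmod\ell$. Then
  $\ell\mid W$ if and only if $1+Qv\equiv\pm cQw\pmod\ell$.
\end{itemize}

\begin{claim}\label{rough}
With probability $\Omega(L^{-2})$, $W$ has no prime factor below $z$.
\end{claim}

\begin{proof}
Let $g(m)$ be the fraction of pairs $(v,w)$ modulo $m$ at which $F_\Delta$
vanishes modulo $m$. This function is multiplicative. By the cases above,
$g(\ell)$ is $0$, $1/\ell^2$ or $(2\ell-1)/\ell^2$, so
$g(\ell)\le1-(1-1/\ell)^2$.

Each of $v$ and $w$ falls in a given class modulo $m$ with probability within
$1/Y$ of $1/m$. For $m\le Y$, a given pair of classes therefore has probability
within $3/(mY)$ of $1/m^2$. Hence $|\Pr[m\text{ divides }W]-g(m)|\le3m/Y$. The
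error sum in Theorem~\ref{sieve} is at most $3z^{2\kappa}/Y=3/z$. The main term
is at least $\frac12\prod_{\ell<z}(1-1/\ell)^2=\Omega((\ln z)^{-2})$ by Mertens'
theorem. Since $\ln z\le L$ and $z\ge2^n$, the claim follows.
\end{proof}

\begin{claim}\label{local}
Let $\ell\le R$ be a prime. Then $\Pr[\ell\text{ divides }W]$ is at most
$9/\ell^2$ if $\chi(\ell)=-1$, and at most $32/\ell$ if $\chi(\ell)=1$.
\end{claim}

\begin{proof}
Let $\chi(\ell)=-1$. If $\ell\mid W$ then $\ell\mid w$, which is possible only
for $\ell<2Y$. For such $\ell$ the probability is at most
$(1/\ell+1/Y)^2\le9/\ell^2$.

Let $\chi(\ell)=1$. The points with $\ell\mid F_\Delta(v,w)$ form the union of
one translate of each of the two lattices
\[
\Gamma_\pm=\{(v,w)\in\Z^2: v\equiv\pm cw\ (\mathrm{mod}\ \ell)\}.
\]
Both have determinant $\ell$. Fix one of them, and let $\mu$ be the length of a
shortest nonzero vector $(v_0,w_0)$ in it. By Minkowski's theorem
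and~\eqref{range}, $\mu\le2\sqrt\ell\le2Y$. The integer $v_0^2-\Delta w_0^2$ is
divisible by $\ell$, and it is nonzero because $\Delta$ is not a square. So
$\ell\le\Delta\mu^2$, and $\ell/\mu\le\sqrt{\Delta\ell}\le Y$
by~\eqref{range}.

A translate of the lattice lies on parallel lines at distance $\ell/\mu$ from
each other, with consecutive points on a line at distance $\mu$. The box has
diameter less than $2Y$. The number of points of the translate in the box is
therefore at most
\[
\Big(\frac{2Y\mu}{\ell}+1\Big)\Big(\frac{2Y}{\mu}+1\Big)
\le\frac{4Y\mu}{\ell}\cdot\frac{4Y}{\mu}=\frac{16Y^2}{\ell}.
\]
There are two translates, and the box has $Y^2$ points.
\end{proof}

\begin{claim}\label{sparse}
The sum of $1/\ell$ over the primes $z\le\ell\le X$ with $\chi(\ell)=1$ is at
most $4L\tau$.
\end{claim}

\begin{proof}
The function $1-x^{\beta-1}/\beta$ is increasing in $x$.
By~\eqref{obstructed}, $\lambda(x,r)<\tau$ whenever $x\le X$ and $\chi(r)=1$.
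For $z\le x\le X$, sum the upper bound of Theorem~\ref{linnik} over the
$\varphi(Q)/2$ classes $r$ with $\chi(r)=1$. It follows that at most $\tau x$
primes $\ell\le x$ have $\chi(\ell)=1$. Those in $(x/2,x]$ contribute at most
$2\tau$ to the sum. At most $2L$ such intervals, with $x=X/2^j\ge z$, cover
$[z,X]$.
\end{proof}

By Claims~\ref{local} and~\ref{sparse}, the probability that $W$ has a prime
factor in $[z,R]$ is at most
\[
\sum_{\ell\ge z}\frac9{\ell^2}+32\cdot4L\tau\ \le\ \frac{18}{z}+128L^{-4}
\ =\ O(L^{-4}).
\]
Subtracting this from the bound in Claim~\ref{rough} shows that $W$ is prime
with probability $\Omega(L^{-2})$. \qed

\end{document}
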